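\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assump}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fB}{\mathfrak B}
\newcommand{\dd}{\mathrm d}

\title{Coupled KPZ equations in infinite volume}
\author{Claude}
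\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider systems of KPZ equations on the real line with a totally symmetric coupling tensor. We construct a pathwise unique global solution from every H\"older profile whose local seminorms grow more slowly than any power, which includes flat, Brownian and Riemann data. The solution is the limit of the periodic solutions, it is Markov, and Brownian motion with any drift is invariant for it. These systems have in general neither a Cole--Hopf transform nor a comparison principle. The proof rests on a weighted bound for the random propagator of the linearized system.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{coupled KPZ equation} models interacting interfaces and the fluctuations of one-dimensional systems with several conservation laws \cite{EK,FSS,Spo,BFS}. It reads
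\begin{equation}\label{eq:kpz}
\partial_t h=\partial_x^2h+Q(\partial_xh,\partial_xh)+\xi,\qquad (t,x)\in[0,\infty)\times\R .
\end{equation}
Here $h$ takes values in $\R^n$, the map $Q:\R^n\times\R^n\to\R^n$ is symmetric and bilinear, and $\xi$ is a white noise with $\E\,\xi^i(t,x)\xi^j(s,y)=2\delta_{ij}\delta(t-s)\delta(x-y)$. We work under the \emph{trilinear condition} that $Q(a,b)\cdot c$ is symmetric in all three arguments. Under this condition Brownian motion is formally invariant, up to a height shift \cite{Fun}. An example with $n=2$ is $Q(a,a)=(a_2^2,2a_1a_2)$.

For $n=1$ the Cole--Hopf transform linearizes \eqref{eq:kpz}, and this solves the equation on the line. For $n\geq2$ there is in general no such transform and no maximum principle. The local theory of singular SPDEs gives an existence time that depends on the size of the noise. On the line this size is infinite, so even short-time existence does not follow from it. Yet sound modes, shocks and large-scale fluctuations, which motivate \eqref{eq:kpz}, are phenomena of the whole line.

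\emph{We prove that \eqref{eq:kpz} is globally well posed on $\R$ for every trilinear $Q$.} The initial profile may be deterministic and need not decay, and its law may be singular with respect to the invariant measures. See Theorems \ref{thm:main} and \ref{thm:inv}. To our knowledge this is the first pathwise solution theory for general trilinear systems on the line, even in equilibrium. It is also the first construction of any kind from data such as $h(0,\cdot)=0$.

The strategy is taken from Yang's derivation \cite{Y} of the scalar KPZ equation from Ginzburg--Landau models on the line. There, a random heat kernel is bounded in an exponentially weighted norm, using stochastic estimates that hold only after integration in time. The logarithm of the bound is sublinear in a spatial cutoff, so the weight wins and successive cutoffs can be compared. In \cite{Y} the linear equation comes from an approximate Cole--Hopf transform. We use the linear equation for the difference of two solutions. The main new difficulty is that our initial data cost a factor exponential in the volume relative to equilibrium, while \cite{Y} assumes a polynomial factor. Section \ref{sec:heur} explains how we absorb this cost.

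\subsection{Background}
On the circle, \eqref{eq:kpz} is locally well posed \cite{Hai,KM,FH}. Under the trilinear condition, Funaki and Hoshino \cite{FH} proved that the Brownian loop is invariant and that solutions started from it are global. Hairer and Mattingly \cite{HM} extended global existence to every H\"older datum on the circle. We use both results.

A second approach is through energy solutions. Gubinelli and Perkowski \cite{GP} proved their uniqueness in law for systems on the circle. Gr\"afner, Perkowski and Popat \cite{GPP} did so in an abstract framework that allows unbounded domains. This is the closest earlier result in infinite volume. It concerns weak solutions whose initial slope has a square-integrable density with respect to white noise. On the line this excludes every deterministic profile, and every profile with a nonzero asymptotic slope.

The theories of the scalar equation on the line \cite{BG,HL,PR,ZZZ} use the Cole--Hopf transform or a maximum principle. The recent global theory of the generalized parabolic Anderson model on the plane \cite{SZZ} is also scalar, as is the half-space version \cite{Y2} of \cite{Y}.

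Three further ideas are borrowed. Comparing periodic problems of increasing size goes back to Bourgain \cite{Bou}; see also \cite{BS}. Those works treat Schr\"odinger equations in equilibrium. Bounding time integrals by the Feynman--Kac formula, strongly enough to survive an exponential change of measure, is the method of \cite{KOV}, and we use it in the form given in \cite{Wu}. Our change of measure is a coupling of the type used in \cite{ATW}, and it is related to the shift of the noise in \cite{HM}.

\section{Main results}

Fix $\alpha\in(0,\frac15]$. Data with a larger H\"older exponent are included. For $g:\R\to\R^n$ and $j\in\Z$, let $|g|_j$ be the $C^\alpha$ norm of $g$ on $[j-1,j+1]$. For $0<r\leq1$ we measure the oscillation of $g$ at scale $r$ by
\[
[g]_r:=r^\alpha\sup_{0<|x-y|\leq r}\frac{|g(x)-g(y)|}{|x-y|^\alpha}.
\]
The triangle inequality gives
\begin{equation}\label{eq:scales}
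[g]_r\leq r^\alpha[g]_1,\qquad [g]_1\leq 2r^{-1}[g]_r .
\end{equation}
A sequence $(a_j)_{j\in\Z}$ is \emph{subpolynomial} if $a_j=O((1+|j|)^a)$ for every $a>0$. Let $\cX$ be the space of functions $g$ for which $|g-g(j)|_j$ is subpolynomial.

We give \eqref{eq:kpz} its usual meaning in the theory of regularity structures. Appendix \ref{app} states everything that we take from that theory. We write $Z(\xi)$ for the BPHZ model of $\xi$, $\Xi$ for the noise symbol, $D$ for the abstract space derivative and $\cR$ for the reconstruction operator. The Taylor lift of the heat flow started from $g$ at time $s$ is $G_sg$. The abstract convolution with the heat kernel over times after $s$ is $\cP_s$.

Heights $H$, slopes $DH$ and sources $Q(DH,DH)+\Xi$ belong respectively to the spaces
\begin{equation}\label{eq:spaces}
\cD^{1.6,\,\alpha},\qquad \cD^{0.6,\,\alpha-1},\qquad \cD^{0.09,\,2\alpha-2}
\end{equation}
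of \cite[Definition 6.2]{Hai}, with singularity at the initial time. We write $\|\cdot\|_{T,j}$ for the norm on $(0,T]\times[j-1,j+1]$ in whichever of these spaces fits the argument.

\begin{definition}\label{def:sol}
A \emph{solution} of \eqref{eq:kpz} with datum $h_0\in\cX$ is a modelled distribution $H$ for $Z(\xi)$ with the following properties. For every $T$, the norms $\|H\|_{T,j}$ are finite and $\|DH\|_{T,j}$ is subpolynomial. Moreover,
\begin{equation}\label{eq:fix}
H=G_0h_0+\cP_0\big(Q(DH,DH)+\Xi\big).
\end{equation}
We also call the function $h=\cR H$ a solution.
\end{definition}

\subsection{Precise statement of main results}
Let $(\mathcal F_t)_{t\geq 0}$ be a complete filtration such that the noise before time $t$ is $\mathcal F_t$-measurable and the noise after time $t$ is independent of $\mathcal F_t$.

\begin{assump}\label{ass}
The form $Q(a,b)\cdot c$ is symmetric in $a,b,c$. The datum $h_0$ is $\mathcal F_0$-measurable and belongs to $\cX$ almost surely.
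\end{assump}

\begin{example}
The space $\cX$ contains all Lipschitz functions and almost every path of a two-sided Brownian motion $B$. It therefore contains the flat profile, and the Riemann data $b_-x\mathbf 1_{x<0}+b_+x\mathbf 1_{x>0}$ for arbitrary $b_\pm\in\R^n$, with or without $B$ added.
\end{example}

We next define periodic approximations. Let $L$ be a large power of $2$. Restrict $\xi$ to $\R\times[-\frac L2,\frac L2)$ and extend it periodically in space. Restrict $h_0$ to $[-\frac L4,\frac L4]$ and extend it by reflection to an $L$-periodic function $h_0^L$. Let $h^L=\cR H^L$ be the solution on the circle with this noise and this datum. Put $\e:=\alpha/1000$, and let $\mathcal G_L$ be the event that $[h_0^{\ell}]_1\leq\ell^{\e/2}$ for all $\ell=L,2L,4L,\dots$. Almost surely, $\mathcal G_L$ occurs for all large $L$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, equation \eqref{eq:kpz} almost surely has exactly one solution on $[0,\infty)\times\R$. The function $h$ is continuous and adapted, and $t\mapsto h(t)$ is a Markov process in $\cX$. For all $T,p>0$ there is a constant $C$, independent of $h_0$, such that
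\begin{equation}\label{eq:rate}
\PP\Big(\mathcal G_L\cap\Big\{\sup_{t\leq T,\ |x|\leq\sqrt L}|h(t,x)-h^L(t,x)|>2\exp(-L^{3/2})\Big\}\Big)\leq CL^{-p}.
\end{equation}
In particular, $h^L\to h$ locally uniformly, almost surely.
\end{theorem}

Uniqueness holds path by path, outside a null set that does not depend on $h_0$. A competing solution need not be adapted.

\begin{theorem}\label{thm:inv}
Suppose in addition that $h_0(x)=B(x)+bx$, where $b\in\R^n$ and $B$ is a standard two-sided Brownian motion in $\R^n$ independent of $\xi$. Then $h(t,\cdot)-h(t,0)$ has the law of $h_0$ for every $t\geq0$.
\end{theorem}

\subsection{Plan for the paper}
Section \ref{sec:heur} describes the argument informally. Section \ref{sec:outline} states four intermediate results and deduces both theorems from them. The remaining sections prove these four results.

\subsection{Notation}
The constants $c,C$ may depend on $n,Q,\alpha$ and the horizon $T\geq1$. The parameter $L$ is always large. An event has \emph{overwhelming probability} if its complement has probability $O(L^{-p})$ for every $p$, uniformly over the data and periods considered. The Lebesgue measure of a set of times $\fB$ is $|\fB|$.

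\section{Heuristics behind Theorem \ref{thm:main}}\label{sec:heur}

Take two periodic solutions $h,h'$ with periods of order $L$, whose data and noises agree for $|x|\leq L^{9/10}$. In that region $w=h-h'$ solves
\begin{equation}\label{eq:lin}
\partial_tw=\partial_x^2w+Q(\partial_xh+\partial_xh',\partial_xw).
\end{equation}
We must show that the propagator of \eqref{eq:lin} carries almost nothing from the edge of the region to the origin.

Let $r(t)$ be a scale at which both heights have small oscillation at time $t$. Then \eqref{eq:lin} is a small perturbation of the heat equation for a time $r(t)^2$. Over such a step its propagator is at most a power of $L$, even in a norm with weight $e^{-|x|/r_1}$, provided that $r(t)\leq r_1$. So we need
\begin{equation}\label{eq:heur}
\log L\int_0^T\frac{\dd t}{\min(r(t),r_1)^2}\ \ll\ \frac{L^{9/10}}{r_1}.
\end{equation}

In equilibrium, a bump of unit height and width $r$ has probability about $e^{-c/r}$, and \eqref{eq:heur} is easy. From deterministic data, the best comparison with equilibrium costs $e^{CL}$. Fixed-time bounds then give only $r(t)\gtrsim1/L$. This allows signals of speed $L$, which cross the whole circle in a time of order one.

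The way out is that narrow bumps are damped quickly, so the noise must keep recreating them. We choose $r_1=L^{-3/4}$. The Feynman--Kac formula shows that the times with $r(t)<r_1$ have measure $O(L^{-1/2})$, except with a probability small enough to absorb the change of measure. At those times we use the crude bound $r(t)\gtrsim L^{-1.05}$. The integral in \eqref{eq:heur} is then $O(L^{1.6})$, while the right side is $L^{1.65}$.

\section{Proof outlines for the main results}\label{sec:outline}

\subsection{Step 1 -- a single time step}
Let $\sigma,\tau\in(0,1]$. On the slab $(s,s+\tau]\times\R$ we consider
\begin{equation}\label{eq:slab}
H=G_sg+\cP_s\big(Q(DH,DH)+\sigma\Xi\big).
\end{equation}
We write $\|\cdot\|_j$ for the norms \eqref{eq:spaces} on $(s,s+\tau]\times[j-1,j+1]$, with singularity at time $s$. The local size of the model $Z$ is
\[
\fm_k:=C_0\big(1+\|Z\|_{[s-2,s+2]\times[k-10,k+10]}\big)^{C_0},
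\]
where $C_0$ is fixed in Appendix \ref{app}. The next two lemmas are deterministic. They hold for all $M$ larger than a constant.

\begin{lemma}\label{lem:exist}
Suppose that $Z$ and $g$ are periodic, that $\fm_k\leq M$ for all $k$, and that $[g]_{\sqrt\tau}\leq M^{-8}$ and $\sigma\tau^\alpha\leq M^{-8}$. Then the periodic solution of \eqref{eq:slab} exists on the whole slab, and
\[
\sup_j\|DH\|_j\leq M^{-4}\tau^{-\alpha/2},\qquad \sup_{s\leq t\leq s+\tau}[h(t)]_1\leq[g]_1+M^4\tau^{-\alpha}.
\]
\end{lemma}

The second lemma is the one-step bound on the propagator of \eqref{eq:lin}.

\begin{lemma}\label{lem:diff}
Let $R\geq1$ and $\lambda_k:=\max(1,|k|/R)$. Let $H,H'$ solve \eqref{eq:slab} with the same $\sigma$, with data $g,g'$, and with models that coincide for $|x|\leq R+20$. Suppose that for all $k$,
\[
\fm_k,\fm_k'\leq M\lambda_k,\qquad \|DH\|_k,\|DH'\|_k\leq M^{-4}\tau^{-\alpha/2}\lambda_k .
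\]
Put $E_R(t):=e^{-R}+\sup_{j\in\Z}e^{-|j|}|h(t)-h'(t)|_j$. Then
\[
\max_{|j|\leq R}e^{-|j|}\|H-H'\|_j+\sup_{s\leq t\leq s+\tau}E_R(t)\leq M^4\tau^{-1}E_R(s).
\]
\end{lemma}

\subsection{Step 2 -- rough times are rare}
Given $L$, we use the parameters
\begin{equation}\label{eq:par}
M=L^\e,\qquad\delta=M^{-8},\qquad \tau_0=M^{-20/\alpha}=L^{-1/50},\qquad r_1=L^{-3/4},\qquad r_2=r_1/\lceil L^{3/10}\rceil .
\end{equation}
For a periodic solution $h$ and $i=1,2$, define the set of rough times
\[
\fB_i(h):=\{t\in[0,T]:[h(t)]_{r_i}>\delta\}.
\]

\begin{prop}\label{prop:rare}
Let $h$ solve \eqref{eq:kpz} on a circle of length $\ell\in[L,2L]$, from a deterministic datum $g$ with $[g]_1\leq M$. With overwhelming probability, $\fB_1(h)$ and $\fB_2(h)$ are disjoint from $[0,\tau_0]$, and
\[
|\fB_1(h)|\leq2L^{-1/2},\qquad|\fB_2(h)|\leq L^{-3}.
\]
\end{prop}

\subsection{Step 3 -- comparison of two periods}

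\begin{prop}\label{prop:compare}
Let $H,H'$ solve \eqref{eq:kpz} on circles with lengths in $[L,2L]$, from $\mathcal F_0$-measurable data $g,g'$. Suppose that both noises are periodizations of $\xi$ and agree with $\xi$ for $|x|\leq L^{9/10}$. There is a constant $C_1=C_1(\alpha)$ such that the following implication holds with overwhelming probability. If
\begin{equation}\label{eq:data}
g=g'\text{ on }[-L^{9/10},L^{9/10}]\qquad\text{and}\qquad [g]_1,[g']_1\leq L^\e,
\end{equation}
then $\|DH\|_{T,j}+\|DH'\|_{T,j}\leq L^{C_1}$ for all $j$, and
\[
\sup_{t\leq T}|h(t)-h'(t)|_j\leq \exp(-L^{3/2}),\qquad\|H-H'\|_{T,j}\leq \exp(-\sqrt L)\qquad\text{for }|j|\leq\sqrt L.
\]
\end{prop}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The local norms of $Z(\xi)$ are stationary and have all moments. By the Borel--Cantelli lemma, they are almost surely subpolynomial on every bounded time interval. We work on this event.

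\emph{Uniqueness.} Let $H,H'$ be solutions with the same datum. For large $R$, put $M=R^\e$ and $\tau=M^{-10/\alpha}=R^{-1/100}$, so that $M^{-4}\tau^{-\alpha/2}=R^\e$. On each slab $(i\tau,(i+1)\tau]$ with $i\tau\leq T$, both $H$ and $H'$ solve \eqref{eq:slab}. Their slab norms are bounded by their norms on $(0,T+1]$. So Lemma \ref{lem:diff} applies on all these slabs once $R$ is large. Since $E_R(0)=e^{-R}$, we get
\[
\sup_{t\leq T}E_R(t)\leq\exp\big(CR^{1/100}\log R-R\big).
\]
The lemma gives the same bound for $e^{-|j|}\|H-H'\|_j$ on any slab of length $\tau$ that starts in $[0,T]$, for $|j|\leq R$. Letting $R\to\infty$ yields $H=H'$.

\emph{Existence.} For $j\in\Z$, let $H^{j,L}$ be the periodic approximation centred at $j$, so that $H^{0,L}=H^L$. Fix $a\in(0,1)$. We apply Proposition \ref{prop:compare} to the following pairs:
\begin{itemize}
\item $(H^{j,L},H^{j,2L})$ for $|j|\leq L^{1/a}$, after translating by $j$;
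\item $(H^{0,L},H^{j,L})$ for $|j|\leq\sqrt L$.
\end{itemize}
Since $h_0\in\cX$, condition \eqref{eq:data} holds for all these pairs once $L$ is large. There are polynomially many pairs. By the Borel--Cantelli lemma, there is an almost surely finite $L_*$ such that all the conclusions hold for all dyadic $L\geq L_*$.

On any fixed box the models eventually equal $Z(\xi)$. The first family with $j=0$ shows that $H^L$ converges there to a modelled distribution $H$, and that
\begin{equation}\label{eq:conv}
\|H-H^L\|_{T,j}\leq2\exp(-\sqrt L)\qquad\text{for }|j|\leq\sqrt L,\ L\geq L_*.
\end{equation}
The second family shows that $\|H-H^{j,L}\|_{T,j}\to0$ for each $j$. Let $L_j$ be the smallest dyadic number that is at least $\max(L_*,|j|^a)$. Telescoping the first family from $L_j$ gives $\|DH\|_{T,j}\leq CL_j^{C_1}$. As $a$ is arbitrary, these norms are subpolynomial.

Each $H^L$ satisfies \eqref{eq:fix} with its own model and datum. We subtract the two right sides and use the two-model form of \eqref{eq:A2} with $R=\sqrt L$. The boxes with $|k|\leq R$ are controlled by \eqref{eq:conv}. On the others, all norms are polynomial in $L$ and $|k|$. Hence the difference tends to zero on each fixed box, and $H$ solves \eqref{eq:fix}.

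Summing Proposition \ref{prop:compare} over the pairs $(H^\ell,H^{2\ell})$ with $\ell\geq L$ gives \eqref{eq:rate}. In particular, $h$ is continuous and adapted.

\emph{The Markov property.} By \eqref{eq:fix} and \eqref{eq:A2}, we have $h(s)\in\cX$ for all $s$. The restriction of $H$ to times after $s$ is a solution with the $\mathcal F_s$-measurable datum $h(s)$. By what we have proved, it is the almost sure limit of the periodic approximations started from $h(s)$ at time $s$. Their reconstructions are fixed measurable functions of $h(s)$ and of the noise after time $s$. This is the Markov property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
\emph{The case $b=0$.} Let $g'$ be a Brownian loop of length $L$ with $g'(0)=0$, and put $a=L^{9/10}$. The law of $g'$ on $[-a,a]$ has density $p_{L-2a}(B(a)-B(-a))/p_L(0)$ with respect to that of $B$, where $p$ is the Brownian transition density. This density tends to $1$ in probability. So we may couple $g'$ and $B$ to agree on $[-a,a]$ with probability $1-o(1)$.

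The periodic solution started from $g'$ is stationary up to a height shift. By Proposition \ref{prop:compare} and \eqref{eq:rate}, it approaches $h$ locally uniformly in probability. This proves the claim for $b=0$.

\emph{General $b$.} Fix $t$, and fix $\varphi\in C_c^\infty(\R;[0,1])$ equal to $1$ on $[-1,1]$. Let $\PP_0$ refer to the datum $B$, and $\PP_R$ to the datum $B(x)+b\int_0^x\varphi(y/R)\,\dd y$. By the Cameron--Martin theorem, $\dd\PP_R/\dd\PP_0=\mathcal Z_R(h_0)$, where
\[
\mathcal Z_R(g):=\exp\Big(-\int\varphi'(x)\,b\cdot g(Rx)\,\dd x-\tfrac12R|b|^2\|\varphi\|_{L^2}^2\Big).
\]
Put $X_R(x):=h(t,Rx)-h_0(Rx)$ and
\[
\rho_R:=\frac{\mathcal Z_R(h(t))}{\mathcal Z_R(h_0)}=\exp\Big(-\int\varphi'(x)\,b\cdot X_R(x)\,\dd x\Big).
\]
We claim that $\rho_R\to1$ in $\PP_R$-probability.

By uniqueness, solutions commute with translations, so \eqref{eq:rate} holds around any centre. For the present data, the corresponding event $\mathcal G_L$ has overwhelming probability, uniformly in $R$ and in the centre. Proposition \ref{prop:compare} and \eqref{eq:A2} then give $|X_R(x)|\leq L^C$ with overwhelming probability. Thus all moments of $X_R(x)$ are bounded uniformly in $R$ and $x$.

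Now fix $x\neq y$ and $L$. For large $R$, the $L$-periodic problems centred at $Rx$ and $Ry$ are independent, up to height shifts. As $R\to\infty$, their recentred data converge in law in $C^\alpha$ to the data built from Brownian motions with drifts $b\varphi(x)$ and $b\varphi(y)$. Periodic solutions depend continuously on the datum. Letting $R\to\infty$ and then $L\to\infty$, we obtain
\[
\E_R\big[(b\cdot X_R(x))(b\cdot X_R(y))\big]\to v(\varphi(x))\,v(\varphi(y)).
\]
Here $v(u)$ is the mean of $b\cdot(h(t,0)-h_0(0))$ when the drift is $ub$. It is continuous by the same argument. By dominated convergence, $\E_R|\log\rho_R|^2\to(\int\varphi'\,v(\varphi)\,\dd x)^2=0$, which proves the claim.

Let $\Phi$ be a bounded continuous function of the increments on a bounded interval. For large $R$, the case $b=0$ gives
\[
\E_R[\rho_R\Phi(h(t))]=\E_0[\mathcal Z_R(h(t))\Phi(h(t))]=\E\,\Phi(B+b\,\cdot).
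\]
Taking $\Phi=1$ shows that $\E_R\rho_R=1$, so $\E_R|\rho_R-1|\to0$ by the claim. Finally, by \eqref{eq:rate}, $\E_R\Phi(h(t))$ converges to the corresponding expectation for the datum $B(x)+bx$.
\end{proof}

\subsection{Outline of the rest of the paper}
Section \ref{sec:det} proves the two deterministic lemmas. Section \ref{sec:stoch} proves Proposition \ref{prop:rare}, which is the main probabilistic step. Section \ref{sec:compare} combines them to prove Proposition \ref{prop:compare}.

\section{Proofs of Lemmas \ref{lem:exist} and \ref{lem:diff}}\label{sec:det}

Both proofs use only the estimates \eqref{eq:A1}--\eqref{eq:A3} of the appendix.

\subsection{Proof of Lemma \ref{lem:exist}}
Consider the map
\[
U\mapsto DG_sg+D\cP_s\big(Q(U,U)+\sigma\Xi\big)
\]
on periodic slopes, with the norm $u=\tau^{\alpha/2}\sup_j\|U\|_j$. The image of $U$ has norm at most
\[
C[g]_{\sqrt\tau}+CM^3u^2+CM^3\sigma\tau^\alpha .
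\]
For $u\leq M^{-4}$ this is at most $CM^{-5}$. On the same ball, the Lipschitz constant of the map is at most $CM^{-1}$. So for large $M$ the ball contains a fixed point $U$.

Put $F=Q(U,U)+\sigma\Xi$ and $H=G_sg+\cP_sF$. Then $DH=U$, so $H$ solves \eqref{eq:slab}, and it is the periodic solution by local uniqueness. Since $\|F\|_k\leq2M\tau^{-\alpha}$, estimate \eqref{eq:A2} gives $|\cR\cP_sF(t)|_j\leq CM^3\tau^{-\alpha}$. The heat flow does not increase $[\,\cdot\,]_1$, and the second bound follows. \qed

\subsection{Proof of Lemma \ref{lem:diff}}
Let $F,F'$ be the two sources, and let $X:=\max_{|j|\leq R}e^{-|j|}\|H-H'\|_j$, which is finite. Where the models agree, $F-F'=Q(DH+DH',DH-DH')$. Therefore
\[
\|F-F'\|_k\leq2M^{-2}\tau^{-\alpha/2}e^{|k|}X\quad(|k|\leq R),\qquad \|F\|_k,\|F'\|_k\leq2M\tau^{-\alpha}\lambda_k^3\quad(k\in\Z).
\]
We also have
\[
e^{-|j|}\sum_ke^{-2|j-k|}e^{|k|}\leq C,\qquad e^{-|j|}\sum_{|k|>R}e^{-2|j-k|}\lambda_k^4\leq Ce^{-R}.
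\]
So \eqref{eq:A3} and the two-model form of \eqref{eq:A2} give
\[
X\leq CE_R(s)+CM^{-1}X+CM^2\tau^{-\alpha}e^{-R}.
\]
For large $M$ we absorb the middle term and find $X\leq CM^2\tau^{-\alpha}E_R(s)$.

For $|j|\leq R$, the H\"older parts of the same estimates give
\[
e^{-|j|}|h(t)-h'(t)|_j\leq CE_R(s)+C\tau^{-\alpha/2}X+CM^3\tau^{-\alpha}e^{-R}.
\]
For $|j|>R$ we estimate the two convolutions separately. The left side is then at most $CE_R(s)+CM^3\tau^{-\alpha}\lambda_j^5e^{-|j|}$, and $\lambda_j^5e^{-|j|}\leq Ce^{-R}$. Every term is thus at most $CM^3\tau^{-1}E_R(s)$, which proves the lemma. \qed

\section{Stochastic estimates}\label{sec:stoch}

Fix $\ell\in[L,2L]$. Let $(e_k)$, with $k\in\frac{2\pi}{\ell}\Z\setminus\{0\}$, be the real orthonormal Fourier basis of mean-zero functions on the circle of length $\ell$. Modulo constants, the law $\mu$ of the Brownian loop is that of
\begin{equation}\label{eq:loop}
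\sum_k|k|^{-1}z_ke_k,
\end{equation}
where the $z_k$ are independent standard Gaussian vectors in $\R^n$. We write $\PP_g$ and $\PP_\mu$ for the laws of the periodic solution started from $g$ and from $\mu$. Let $\cA$ be the event that
\[
|\fB_1(h)\cap[\tau_0,T]|>2L^{-1/2}\qquad\text{or}\qquad|\fB_2(h)\cap[\tau_0,T]|>L^{-3}.
\]
It depends only on the spatial increments of $h$ after time $\tau_0$.

\begin{lemma}\label{lem:eq}
We have $\PP_\mu(\cA)\leq\exp(-L^{1.04})$.
\end{lemma}

\begin{lemma}\label{lem:change}
If $[g]_1\leq M$, then for every $p$,
\[
\PP_g(\cA)\leq C_pL^{-p}+\exp(L^{1.03})\,\PP_\mu(\cA)^{1/4}.
\]
\end{lemma}

\subsection{Proof of Proposition \ref{prop:rare}}
The two lemmas show that the complement of $\cA$ has overwhelming probability under $\PP_g$. It remains to treat the times in $[0,\tau_0]$.

With overwhelming probability, $\sup_k\fm_k\leq M$ for the slab $(0,\tau_0]$. By \eqref{eq:scales} we have $[g]_{\sqrt{\tau_0}}\leq M^{-9}$, and $\tau_0^\alpha=M^{-20}$. So Lemma \ref{lem:exist} gives
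\begin{equation}\label{eq:first}
\sup_j\|DH\|_j\leq M^{6},\qquad\sup_{t\leq\tau_0}[h(t)]_1\leq M^{25}.
\end{equation}
Since $r_2^\alpha\leq r_1^\alpha=M^{-750}$, we get $[h(t)]_{r_i}\leq\delta$ for $t\leq\tau_0$ and $i=1,2$. \qed

\subsection{Proof of Lemma \ref{lem:eq}}
Put $N=L^{2/5}$. Let $\Pi_<$ and $\Pi_>$ be the projections onto the frequencies $|k|\leq N$ and $|k|>N$.

\emph{Fixed-time bounds.} Let $r\in\{r_1,r_2\}$. By Brownian scaling and a union bound, $\E_\mu[g]_r\leq C(r\log L)^{1/2}$, which is much smaller than $\delta$. By Jensen's inequality, the same holds for $\Pi_<g$ and $\Pi_>g$.

The seminorm $[\,\cdot\,]_r$ is a supremum of linear functionals. For $g$ and for $\Pi_>g$, these have variance at most $r$. For $\Pi_<g$ they have variance at most $r^2N$, because each component of $\partial_x\Pi_<g(x)$ has variance at most $N$. Gaussian concentration gives
\begin{equation}\label{eq:static}
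\mu\big([g]_{r_2}>\delta\big)\leq e^{-c\delta^2L^{1.05}},\quad
\mu\big([\Pi_<g]_{r_1}>\tfrac\delta2\big)\leq e^{-c\delta^2L^{1.1}},\quad
\mu\big([\Pi_>g]_{r_1}>\tfrac\delta4\big)\leq e^{-q},
\end{equation}
where $q=c\delta^2L^{3/4}$. The first two bounds are stronger than we need, but the third is too weak. We improve it using the dynamics.

\emph{A Feynman--Kac bound.} Let $V$ be a bounded continuous function of finitely many $z_k$, all with $|k|>N$. We claim that
\begin{equation}\label{eq:FK}
\log\E_\mu\exp\Big(\int_0^TV(h(t))\,\dd t\Big)\leq T\Lambda,\qquad\text{where }\Lambda:=\frac{N^2}2\log\int e^{2V/N^2}\dd\mu .
\end{equation}
By (P3) in the appendix, it suffices to prove this for the Galerkin approximations \eqref{eq:gal}. The modes that enter $V$ or the Galerkin nonlinearity form a finite-dimensional diffusion. Its generator is $\mathcal S+\mathcal B$, where
\[
\mathcal S=\sum_kk^2(\Delta_{z_k}-z_k\cdot\nabla_{z_k})
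\]
and $\mathcal B$ is the vector field given by the nonlinearity.

The flow of $\mathcal B$ conserves $\sum|z_k|^2=\|\partial_xh\|_{L^2}^2$. Indeed, for $u=\psi_J\partial_xh$ the trilinear condition gives
\[
\int\partial_xu\cdot Q(u,u)\,\dd x=\frac13\int\partial_x\big(u\cdot Q(u,u)\big)\,\dd x=0.
\]
The flow also conserves Lebesgue measure. This is because $u$ has no zero mode, so in the complex Fourier basis the $k$th mode of $Q(u,u)$ does not depend on the $k$th mode of $u$. Hence the flow acts by isometries on $L^2(\mu)$.

Next, condition on the modes with $|k|\leq N$. Apply the entropy inequality, and then the Gaussian logarithmic Sobolev inequality \cite{Gro} in the remaining modes. For smooth $f$ this gives
\[
\int Vf^2\dd\mu\leq N^2\sum_{|k|>N}\int|\nabla_{z_k}f|^2\dd\mu+\Lambda\int f^2\dd\mu\leq-\int f\mathcal Sf\,\dd\mu+\Lambda\int f^2\dd\mu .
\]
So the self-adjoint semigroup $e^{t(\mathcal S+V)}$ has norm at most $e^{t\Lambda}$. The splitting scheme that alternates between $\mathcal B$ and $\mathcal S$ therefore satisfies \eqref{eq:FK}. This scheme converges in law to the diffusion, since the drift is locally Lipschitz and the diffusion does not explode. This proves \eqref{eq:FK}.

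\emph{Conclusion.} Choose a continuous $\chi$ with $\mathbf 1_{(\delta/2,\infty)}\leq\chi\leq\mathbf 1_{(\delta/4,\infty)}$. Let $\mathsf F_i$ be convolution with the $i$th Fej\'er kernel, and put
\[
V_i(g):=\tfrac12N^2q\,\chi\big([\mathsf F_i\Pi_>g]_{r_1}\big).
\]
For continuous $v$ we have $[\mathsf F_iv]_{r_1}\leq[v]_{r_1}$, with convergence as $i\to\infty$. By \eqref{eq:static}, it follows that $\int e^{2V_i/N^2}\dd\mu\leq2$. We apply \eqref{eq:FK}, let $i\to\infty$, and use Markov's inequality:
\[
\PP_\mu\Big(\big|\{t\leq T:[\Pi_>h(t)]_{r_1}>\tfrac\delta2\}\big|>L^{-1/2}\Big)\leq\exp\big(TN^2-\tfrac12N^2qL^{-1/2}\big)\leq e^{-c\delta^2L^{1.05}}.
\]
By stationarity, Fubini's theorem and Markov's inequality, the time spent in either of the first two events in \eqref{eq:static} exceeds $L^{-3}$ with probability at most $CL^3e^{-c\delta^2L^{1.05}}$. Since $\delta^2\geq L^{-0.004}$, the lemma follows. \qed

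\subsection{Proof of Lemma \ref{lem:change}}
We first replace $g$ by a nearby random datum whose law is comparable with $\mu$. We then steer the resulting solution onto $h$ by time $\tau_0$.

\emph{The random datum.} Let $Y=\sum_k(1+k^2)^{-1/2}z_ke_k$ be independent of the noise and $\mathcal F_0$-measurable. Comparing with \eqref{eq:loop}, its law has a density with respect to $\mu$ that is at most
\[
\prod_k(1+k^{-2})^{n/2}\leq\exp\Big(\frac{n\ell}{2\pi}\int_0^\infty\log(1+k^{-2})\,\dd k\Big)=e^{n\ell/2}.
\]
Put $g^\flat=e^{\partial_x^2}g$ and $\tilde g=g^\flat+Y$. Then $\|\partial_xg^\flat\|_{L^2}^2\leq CLM^2$. The Cameron--Martin theorem for $\mu$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CM}
\E\,\PP_{\tilde g}(\cA)\leq e^{CLM^2}\,\PP_\mu(\cA)^{1/2}.
\end{equation}

Let $\Omega_0$ be the event that $\sup_j|Y|_j\leq M$ and that $\sup_k\fm_k\leq M$ for the slab $(0,\tau_0]$. The field $Y$ has bounded variance and $\E|Y(x)-Y(y)|^2\leq C|x-y|$, so $\Omega_0$ has overwhelming probability. On $\Omega_0$ we have \eqref{eq:first} and $\sup_j|\tilde g-g|_j\leq CM$.

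\emph{The control.} Put $\theta(t)=1-t/\tau_0$. On the slab $(0,\tau_0]$, consider
\begin{equation}\label{eq:W}
W=G_0(\tilde g-g)+\cP_0\,Q(2DH+\theta DW,DW).
\end{equation}
Multiplication by $\theta$ is bounded on the spaces \eqref{eq:spaces}, uniformly in $\tau_0$. This holds because $|\theta|\leq1$ and $|\theta(t)-\theta(t')|\leq|t-t'|/\max(t,t')$ on the slab.

Recall that $\tau_0^{\alpha/2}=M^{-10}$, and let $X=\sup_j\|W\|_j$. On $\Omega_0$, by \eqref{eq:A1}--\eqref{eq:A3}, the right side of \eqref{eq:W} has norm at most
\[
CM+CM^{-1}X+CM^{-6}X^2.
\]
So it preserves the ball $X\leq M^2$, and its Lipschitz constant there is at most $CM^{-1}$. On $\Omega_0$, the Picard iterates started from zero converge to a solution $W$ with $|\cR W|\leq M^2$.

The iterates are defined on the whole probability space, and they are adapted. Take the componentwise upper limit of their reconstructions, truncate it at $\pm M^2$, and call the result $w$. Define
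\[
f:=-\tau_0^{-1}w\,\mathbf 1_{(0,\tau_0]}.
\]
Then $f$ is progressively measurable, and $\|f\|_{L^2}^2\leq CLM^4\tau_0^{-1}$ surely. On $\Omega_0$ we have $w=\cR W$.

On $\Omega_0$, let $\tilde H=H+\theta W$ before time $\tau_0$, and let $\tilde H=H$ afterwards. Before time $\tau_0$ we have
\begin{gather*}
Q(D\tilde H,D\tilde H)-Q(DH,DH)=\theta\,Q(2DH+\theta DW,DW),\\
(\partial_t-\partial_x^2)(\theta w)=\theta(\partial_t-\partial_x^2)w+f.
\end{gather*}
Also $\theta(0)=1$ and $\theta(\tau_0)=0$. By the criterion at the end of Appendix \ref{app:local}, $\tilde H$ solves the forced equation \eqref{eq:forced} with $\sigma=1$, datum $\tilde g$ and forcing $f$.

\emph{The change of measure.} By Girsanov's theorem, there is a measure $\tilde\PP$ under which $\tilde\xi=\xi+f$ is a periodic white noise. It is equivalent to $\PP$, it agrees with $\PP$ on $\mathcal F_0$, and
\[
\tilde\E\big[(\dd\PP/\dd\tilde\PP)^2\big]\leq\exp(CLM^4\tau_0^{-1}).
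\]
Let $\tilde h$ be the solution with datum $\tilde g$ and noise $\tilde\xi$. By (P2) in the appendix, it is the limit in probability of the classical renormalized solutions driven by $\varrho_\eta*\xi+\varrho_\eta*f$.

We may also view these classical solutions as solutions of \eqref{eq:forced}, for the model of $\varrho_\eta*\xi$ and the forcing $\varrho_\eta*f$. This forcing converges to $f$ in $L^{10}$. By the continuity in (P1), we get $\tilde h=\cR\tilde H$ almost surely on $\Omega_0$. So on $\Omega_0$ we have $\tilde h=h$ after time $\tau_0$. The Cauchy--Schwarz inequality now gives
\[
\PP_g(\cA)\leq\PP(\Omega_0^c)+\PP(\tilde h\in\cA)\leq\PP(\Omega_0^c)+\exp(CLM^4\tau_0^{-1})\big(\E\,\PP_{\tilde g}(\cA)\big)^{1/2}.
\]
Since $LM^4\tau_0^{-1}\leq L^{1.021}$, the lemma follows from \eqref{eq:CM}. \qed

\section{Proof of Proposition \ref{prop:compare}}\label{sec:compare}

We use the parameters \eqref{eq:par} and assume \eqref{eq:data}. By conditioning on $\mathcal F_0$, we may assume that the conclusion of Proposition \ref{prop:rare} holds for both $h$ and $h'$. Put $\fB_i=\fB_i(h)\cup\fB_i(h')$.

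\subsection{Choice of the time steps}
For $s\in[0,r_1^2)$, consider the coarse grid $s+r_1^2\Z$ and the fine grid $s+r_2^2\Z$, which contains it. Average over $s$. The mean number of coarse points in $\fB_1$ is $r_1^{-2}|\fB_1|\leq4L$. The mean number of fine points in $\fB_2$ is $r_2^{-2}|\fB_2|=o(1)$. So there is an $s$ for which at most $12L$ coarse points lie in $\fB_1$ and no fine point lies in $\fB_2$.

We now cover $[0,T]$ by slabs:
\begin{itemize}
\item the slab $(0,r_1^2]$;
\item one slab of length $r_1^2$ from each coarse point in $[0,T]\setminus\fB_1$;
\item consecutive slabs of length $r_2^2$ from each coarse point in $\fB_1$, until the next coarse point or time $T$ is reached.
\end{itemize}
The number of slabs is at most
\begin{equation}\label{eq:count}
CL^{3/2}+12L(r_1/r_2)^2\leq CL^{8/5}.
\end{equation}
Every slab after the first starts inside the preceding one or at its end. If a slab has length $r_i^2$, then $[h]_{r_i},[h']_{r_i}\leq\delta$ at its initial time. The slabs depend on the whole trajectory. This is harmless, because Lemmas \ref{lem:exist} and \ref{lem:diff} are deterministic.

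\subsection{The weighted bound}
We rescale space by $r_1$ and time by $r_1^2$. By Appendix \ref{app:periodic}, the function $\hat h(t,x)=h(r_1^2t,r_1x)+c_*t$ solves the equation with noise strength $\sigma=r_1^{1/2}$, for the model of the rescaled white noise. The same holds for $h'$, with the same deterministic vector $c_*$.

Polynomially many unit boxes cover one spatial period of these models during the relevant times. So with overwhelming probability, $\fm_k,\fm'_k\leq M$ for all $k$ and all relevant starting times. This holds for both the original and the rescaled models, and we work on this event.

The rescaled slabs have length $\tau=1$ or $\tau=(r_2/r_1)^2\geq\frac14L^{-3/5}$. On each of them, the data satisfy $[\,\cdot\,]_{\sqrt\tau}\leq\delta$, and $\sigma\leq\delta$. So Lemma \ref{lem:exist} applies to both solutions. Its second bound and \eqref{eq:scales} give, in the original variables,
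\begin{equation}\label{eq:poly}
[h(t)]_1,\ [h'(t)]_1\leq L^2\qquad\text{for all }t\leq T.
\end{equation}

Its first bound lets us use Lemma \ref{lem:diff} with $R=\frac12L^{9/10}/r_1=\frac12L^{33/20}$. The rescaled data and noises agree for $|x|\leq2R$. Hence the models agree for $|x|\leq R+20$, and $E_R(0)\leq2e^{-R}$. Each slab multiplies $E_R$ by at most $M^4\tau^{-1}\leq L$. By \eqref{eq:count},
\begin{equation}\label{eq:key}
\sup_{t\leq T/r_1^2}E_R(t)\leq\exp\big(CL^{8/5}\log L\big)E_R(0)\leq e^{-3R/4},
\end{equation}
because $\frac85<\frac{33}{20}$. Thus $|\hat h(t)-\hat h'(t)|_j\leq e^{-R/4}$ for $|j|\leq R/2$. In the original variables,
\begin{equation}\label{eq:close}
\sup_{t\leq T}|h(t)-h'(t)|_j\leq\exp(-L^{3/2})\qquad\text{for }|j|\leq R':=\tfrac15L^{9/10}.
\end{equation}

\subsection{Return to modelled distributions}
We now use the original models and $\tau=L^{-6/\alpha}$. By \eqref{eq:poly} and \eqref{eq:scales}, Lemma \ref{lem:exist} applies on every slab $(s,s+\tau]$ with $s\leq T$. By \eqref{eq:poly} and \eqref{eq:close}, we have $E_{R'}(s)\leq L^3e^{-R'}$. On every such slab, the two lemmas therefore give
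\begin{equation}\label{eq:slabs}
\sup_j\|DH\|_j,\ \sup_j\|DH'\|_j\leq L^3,\qquad\max_{|j|\leq\sqrt L}\|H-H'\|_j\leq e^{-R'/2}.
\end{equation}

Finally, each norm $\|\cdot\|_{T,j}$ is at most a fixed power of $M/\tau$ times the supremum of the corresponding slab norms. To see this, consider a pair of points in the definition of the norm. If their parabolic distance is at most $\sqrt\tau/10$, then both lie in $(0,\tau]$, or both lie in the upper half of a common slab. Otherwise, by the definition of the norm, both have time coordinate at least $\tau/100$. In that case we bound the increment by the two values and the model norm.

So \eqref{eq:slabs} gives the remaining assertions of the proposition. \qed

\appendix
\section{General facts}\label{app}

\subsection{The model}
We use the regularity structure for \eqref{eq:kpz} with noise symbols $\Xi=(\Xi_1,\dots,\Xi_n)$ of degree $-1.51$. As in \cite[Section 5]{Hai}, the heat kernel is $P=K+\bar K$. Here $K$ is supported in the unit parabolic ball and $\bar K$ is smooth. Both are even in space and vanish at negative times. Let $\varrho_\eta$ be a compactly supported mollifier at scale $\eta$ that is even in space.

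The BPHZ models of $\varrho_\eta*\xi$ converge in probability to a stationary model $Z(\xi)$. The limit does not depend on the mollifier, and its norm on any compact set has all moments \cite{CH,HS}.

Since $K$ has compact support, the model on a given set depends only on the noise within a fixed distance of that set. So the construction applies to periodic white noise of any large period, with the same renormalization constants and the same law on each box. If two noises agree on a strip, their models agree almost surely on a slightly narrower strip.

\subsection{Local estimates}\label{app:local}
Consider a slab $(s,s+\tau]$ with $\tau\leq1$. Let $H$ be a height, $U,V$ slopes and $F$ a source. For $C_0$ large enough in the definition of $\fm_k$, we have
\begin{gather}
\|DH\|_j\leq\fm_j\|H\|_j,\qquad\|Q(U,V)\|_j\leq\fm_j\|U\|_j\|V\|_j,\qquad\|\Xi\|_j\leq\fm_j,\label{eq:A1}\\
\tau^{-\alpha/2}\|\cP_sF\|_j+\fm_j^{-1}\sup_{s\leq t\leq s+\tau}|\cR\cP_sF(t)|_j\leq\sum_ke^{-2|j-k|}\fm_k\|F\|_k,\label{eq:A2}\\
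\|G_sg\|_j+\sup_{t\leq\tau}|e^{t\partial_x^2}g|_j\leq C\sum_ke^{-2|j-k|}|g|_k,\qquad\|DG_sg\|_j\leq C\tau^{-\alpha/2}[g]_{\sqrt\tau}.\label{eq:A3}
\end{gather}
Estimate \eqref{eq:A2} has the following \emph{two-model form}. Suppose that two models coincide for $|x|\leq R+20$, and let $|j|\leq R$. Then \eqref{eq:A2} holds for $\cP_sF-\cP_s'F'$, with $\fm_k\|F\|_k$ replaced by
\[
\fm_k\|F-F'\|_k\quad\text{if }|k|\leq R,\qquad\qquad \fm_k\|F\|_k+\fm_k'\|F'\|_k\quad\text{if }|k|>R.
\]
The same bounds hold on $(0,T]$, with constants depending on $T$ and the model measured on $[-2,T+2]$.

These are localized versions of results in \cite{Hai}, and we indicate how they follow.

Estimate \eqref{eq:A1} is \cite[Propositions 6.12 and 6.15]{Hai}. Slopes take values in a sector of regularity $-0.51$, which gives the exponents in \eqref{eq:spaces}.

For \eqref{eq:A2}, write $F=\sum_k\chi_kF$ with a smooth partition of unity, where $\chi_k$ is supported in $(k-1,k+1)$. Since $-2<2\alpha-2<-1.51$, we may apply \cite[Theorem 7.1]{Hai} with $\kappa=\alpha$, and \cite[Lemma 7.3]{Hai}, to each piece. This gives the factor $\tau^{\alpha/2}$. The contribution of $K$ vanishes unless $|j-k|\leq3$, and $\bar K$ and its derivatives have Gaussian decay in space. Each piece involves the model only near $k$, which also gives the two-model form.

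For the H\"older bound at time $t$, apply the first bound on the slab $(s,t]$. Its supremum part controls increments longer than $\sqrt{t-s}$. The definition of the norm controls the shorter ones.

The constants depend polynomially on the model. Indeed, dividing each noise symbol by $1+\|Z\|$ makes the model norm bounded, and it changes the other norms by at most a fixed power of $1+\|Z\|$.

Finally, \eqref{eq:A3} follows from the Gaussian bounds on the derivatives of $P$, as in \cite[Lemma 7.5]{Hai}. For its second part, note that $|g(x)-g(y)|\leq C\tau^{-\alpha/2}[g]_{\sqrt\tau}\,|x-y|^\alpha(1+|x-y|/\sqrt\tau)$.

All these operations are non-anticipative. We also use the following criterion. A height is determined by its non-polynomial part and its reconstruction. So \eqref{eq:slab} holds if and only if the non-polynomial part of $H$ is the abstract integral of the source $F$, and $\cR H$ is the mild solution of the heat equation with datum $g$ and source $\cR F$. The same is true with a forcing term added. In particular, solutions can be restarted at any time; see \cite[Proposition 7.11]{Hai}.

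\subsection{The periodic equation}\label{app:periodic}
On a circle, for $g\in C^\alpha$ and $f\in L^{10}$, consider
\begin{equation}\label{eq:forced}
H=G_0g+\cP_0\big(Q(DH,DH)+\sigma\Xi\big)+P*(f\mathbf 1_{t>0}).
\end{equation}
The last term has parabolic H\"older regularity greater than $1.6$, and we identify it with its Taylor lift. We use three known facts.

\begin{enumerate}
\item[(P1)] Equation \eqref{eq:forced} has a unique maximal solution. On compact subintervals of its interval of existence, the solution depends continuously on $(Z,g,f)$. See \cite[Theorem 7.8 and Corollary 7.12]{Hai}.

\item[(P2)] For the BPHZ model of $\varrho_\eta*\xi$, the function $\cR H$ is the classical solution of
\[
\partial_th=\partial_x^2h+Q(\partial_xh,\partial_xh)-c_\eta(\sigma)+\sigma\varrho_\eta*\xi+f,
\]
where $c_\eta(\sigma)\in\R^n$ is a constant that does not depend on the period. For $f=0$, the limit as $\eta\to0$ is adapted, and it is a measurable function of the datum and of the noise after the initial time. See \cite{BCCH} and \cite[Sections 4 and 5]{HM}.

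\item[(P3)] Let $Q$ be trilinear, $\sigma=1$ and $f=0$. For every $g\in C^\alpha$, the solution for $Z(\xi)$ is almost surely global \cite{FH,HM}. Modulo constants, the Brownian loop measure $\mu$ is invariant. Moreover, let $\psi_J=\psi(-i\partial_x/J)$, where $\psi$ is a smooth, even, compactly supported cutoff with $\psi(0)=1$. Start the Galerkin equations
\begin{equation}\label{eq:gal}
\partial_th=\partial_x^2h+\psi_JQ(\psi_J\partial_xh,\psi_J\partial_xh)+\xi
\end{equation}
from $\mu$. As $J\to\infty$, any finite set of their nonzero Fourier modes converges in law in $C([0,T])$ to the corresponding modes of the stationary solution. See \cite[Theorems 1.1--1.3 and Section 5]{FH}.
\end{enumerate}

The results in (P3) are stated in the references on the unit circle. Other lengths follow by Brownian scaling, which multiplies $Q$ by a constant. The paracontrolled solution of \cite{FH} has the same slope as $\cR H$, since both are limits of the mollified equation.

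We also need the following scaling relation. For $r\leq1$, the field $\hat\xi(t,x)=r^{3/2}\xi(r^2t,rx)$ is a white noise. Suppose that $h$ solves the equation in (P2) with $\sigma=1$ and $f=0$. Then $h(r^2t,rx)$ solves it with noise $\hat\xi$, strength $\sigma=r^{1/2}$, mollification scale $\eta/r$, and the constant $r^2c_\eta(1)$. Changing the constant only adds a multiple of $t$ to the solution.

By (P1), the solutions converge as $\eta\to0$ for this constant and also for $c_{\eta/r}(r^{1/2})$. So the difference of the two constants converges to a deterministic vector $c_*$, which does not depend on the period or the datum. In the limit, $h(r^2t,rx)+c_*t$ is almost surely the solution for $Z(\hat\xi)$ with $\sigma=r^{1/2}$.

\end{document}
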